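\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\p{\partial}
\def\G{\mathcal G}
\def\F{\mathcal F}
\def\tg{\tilde g}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{Stable Recovery of a Smooth Metric from Internal and Boundary
Wave Data without Geometric Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Hoop, Kepley and Oksanen recover a Riemannian metric from the
hyperbolic Dirichlet-to-Neumann map in two steps, passing through wave
fields in the interior. They prove that the second step is Lipschitz
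stable under an observability condition. We remove this condition and
show that finitely many sources suffice. We then prove that the two steps
together are logarithmically stable for general smooth metrics, in the
optimal time. The estimate holds in semi-geodesic coordinates for partial
data, and on the whole manifold for full data. Earlier estimates for
general metrics were double logarithmic. The main tool is a unique
continuation estimate whose constant grows only polynomially as the light
cone is approached.
\end{abstract}

\section{Introduction}

We consider the stability of the anisotropic inverse boundary value
problem for the wave equation. Let $M$ be a compact connected smooth
manifold with boundary, of dimension $n\ge2$, let $\Gamma\subset\p M$ be
open and non-empty, and let $T>0$. For a smooth Riemannian metric $g$ on
$M$, denote by $u=u^f$ the solution of
\begin{equation}\label{wave}
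\begin{array}{rcl}
\Box u:=\p_t^2u-\Delta_gu&=&0\quad\text{in }(0,\infty)\times M,\\
u|_{x\in\p M}&=&f,\\
u|_{t=0}=\p_tu|_{t=0}&=&0.
\end{array}
\end{equation}
The data is the Dirichlet-to-Neumann (D-to-N) map
\[
\Lambda_gf=-\p_\nu u^f\,dS_g|_{(0,2T)\times\Gamma},\qquad
f\in C_0^\infty((0,2T)\times\Gamma),
\]
where $\nu$ is the inward unit normal. Thus we record the flux. This is
equivalent to recording $\p_\nu u^f$ when the metric of $\Gamma$ is known,
as it is in \cite{HKO}. We fix an arbitrary integer $\kappa\ge1$ and set
\[
\norm{\Lambda_{\tg}-\Lambda_g}=\sup\Big|\int_0^{2T}\!\!\int_\Gamma
h\,(\Lambda_{\tg}-\Lambda_g)f\,dt\Big|,
\]
the supremum being over $f,h\in C_0^\infty((0,2T)\times\Gamma)$ in the
unit ball of $H^\kappa$. This is weaker than the usual norm
$H_0^1\to L^2$.

The data determines $g$ up to isometry in the region that it can probe.
This follows from the Boundary Control (BC) method
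\cite{Be87,BK,KKL} and Tataru's unique continuation theorem \cite{Ta}.
De Hoop, Kepley and Oksanen \cite{HKO} divide the reconstruction into two
steps. The first solves ill-posed control problems to obtain the internal
data $L_gf=u^f(T,\cdot)\circ\Phi_g$, where $\Phi_g$ is the semi-geodesic
coordinate map of $\Gamma$. The second recovers $\Phi_g^*g$ from $L_g$.
Their main theorem \cite[Section 5]{HKO} bounds the $H^{-2}$ distance
between two metrics by
\begin{equation}\label{theirs}
C\big(\norm{L_{\tg}-L_g}_{L^2\to L^2}
+\norm{(L_{\tg}-L_g)\p_t^2}_{L^2\to H^{-2}}\big).
\end{equation}
It assumes that the metrics are close in $C^2$ and that the wave equation
is stably observable from $\Gamma$, a condition that they obtain from
convexity. No estimate is proved for the first step.

We prove that both steps are stable without any geometric condition.
Theorem \ref{th_gap} gives the bound (\ref{theirs}) with neither
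observability nor closeness. It also shows that the norms in
(\ref{theirs}) are too strong, since their smallness forces the metrics to
agree. Theorem \ref{th_finite} replaces them by the data of finitely many
smooth sources, and gives Lipschitz stability in all integer Sobolev norms
from $H^{-2}$ upwards. Our main results concern the complete problem. For
metrics in a compact family we prove, for all $l$,
\begin{equation}\label{main}
\norm{\Phi_{\tg}^*\tg-\Phi_g^*g}_{C^l(K)}
\le C_l\,\big|\log\norm{\Lambda_{\tg}-\Lambda_g}\big|^{-\mu}.
\end{equation}
Here $K$ is any compact subset of the semi-geodesic chart lying at depth
less than $T$ (Theorem \ref{th_partial}). If $\Gamma=\p M$ and every point
has depth less than $T$, the estimate holds on all of $M$ after a
diffeomorphism fixing the boundary (Theorem \ref{th_full}). By finite
speed of propagation, the data carries no information from depths greater
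than $T$.

H\"older stability is known under geometric assumptions, for instance near
generic simple metrics \cite{SU}. For general metrics, the best estimates
known to us are the double logarithmic ones of Bosi, Kurylev and Lassas
\cite{BKL22} on closed manifolds and of Burago, Ivanov, Lassas and Lu
\cite{BILL} on manifolds with boundary. They concern spectral data and the
Gromov--Hausdorff distance, and whether the double logarithm is optimal is
left open in \cite{BILL}. Filippas and Oksanen \cite{FO1,FO2} obtain a
double logarithm for a potential. For the time-optimal reconstruction,
Belishev \cite{Be26} proves a qualitative stability result and lists
quantitative estimates as an open problem.

The second logarithm in these works comes from unique continuation. At a
fixed distance $\delta$ from the boundary of the maximal cone the
stability is logarithmic \cite{BKL16,LL}, and this is optimal \cite{Le}.
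However, the known constants grow exponentially as $\delta\to0$. The bound
is $\delta^{-N/\delta^4}$ in \cite{FO1}, where it is asked whether the
resulting double logarithm in the whole cone is optimal.
Theorem \ref{th_uc} gives a polynomial constant, and hence a single
logarithm, for solutions bounded in $W^{2,\infty}$. As in the works cited,
we average in time with a Gaussian, an idea due to Robbiano \cite{Ro91}
and Tataru \cite{Ta}, and we cross a family of hyperboloids. The new point
is to make each local step in the Lorentz frame and at the scale of the
hyperboloid. The steps are then uniform, and $O(\log(1/\delta))$
generations of them suffice.

We do not optimize $\mu$, and we do not prove that the logarithm in
(\ref{main}) is necessary. With partial data we make no claim outside the
semi-geodesic chart. Our a priori bounds are smooth, whereas
\cite{BKL22,BILL} assume finitely many curvature bounds and also give
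reconstruction algorithms.

\section{Notation and background from the Boundary Control method}

Throughout, $\G$ is a set of metrics on $M$ that is compact in the
$C^\infty$ topology. Constants $C,c>0$ are uniform over $\G$. They may
depend on $T,\Gamma,\kappa$, and on the compact sets and finite lists of
sources fixed along the way. Objects associated with $\tg$ carry a tilde.
We write $d$ for the distance of $g$, and $|z-y|$ for the distance of a
fixed reference metric on $\p M$.

\subsection{Semi-geodesic coordinates}

We embed $M$ in a closed manifold $\hat M$ and extend the metrics with
uniform smooth bounds. Fix $s_*\in(0,T/3)$ so small that the boundary
normal coordinates $(z,x_n)$ of every $g\in\G$ are valid for
$|x_n|\le3s_*$. For $y\in\p M$, let $\gamma_y$ be the unit speed geodesic
of $\hat M$ with initial velocity $\nu$, and put
$\Phi_g(y,s)=\gamma_y(s)$.

\begin{definition}
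An open set $\Sigma\subset\Gamma\times[0,T)$ is \emph{semi-geodesic} for
$g$ if $(y,s)\in\Sigma$ implies $\{y\}\times[0,s]\subset\Sigma$ and
$d(\Phi_g(y,s),\Gamma)=s$, and if $\Phi_g$ is a diffeomorphism from
$\Sigma$ onto an open subset of $M$. A \emph{column} is a set
$B\times[0,s_K]\subset\Sigma$, where $B\subset\Gamma$ is a compact smooth
domain and $s_K>0$.
\end{definition}

Every compact subset of $\Sigma$ is covered by finitely many columns. On
$\Sigma$ we have $\Phi_g^*g=ds^2+h(y,s)$. Along a unit speed curve in a
column, or in the collar $|x_n|\le 3s_*$, it follows that
$c|\dot y|^2\le1-\dot s^2\le2(1-\dot s)$. If the curve has length $L$ and
joins $(y_0,s_0)$ to $(y_1,s_1)$, then
\begin{equation}\label{defect}
L-(s_1-s_0)\ge c\int_0^L|\dot y|^2\,dt\ge c\,|y_1-y_0|^2/L.
\end{equation}

\subsection{Waves and their inner products}

Write $Wf=W_gf=u^f(T,\cdot)$ and $L_gf=W_gf\circ\Phi_g$. Sources in
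$\F=C_0^\infty((0,T]\times\Gamma)$ need not vanish at $t=T$. For $f\in\F$
the function $W_gf\in C^\infty(M)$ depends continuously on $g$, and
\begin{equation}\label{intertwine}
W\p_t^2f=\Delta_gWf,\qquad Wf|_{\p M}=f(T,\cdot).
\end{equation}
By finite speed of propagation, each $x\in\operatorname{supp}Wf$ satisfies
$d(x,z)\le T-t$ for some $(t,z)\in\operatorname{supp}f$.

Let $\Delta$ be the Dirichlet realization of $\Delta_g$, let
$\psi\in L^2(M)$, and put $w(t)=(-\Delta)^{-1/2}\sin(t\sqrt{-\Delta})\psi$.
By \cite{LLT}, the $L^2$ norm of $\p_\nu w$ on $(t,t+1)\times\p M$ is at
most $C\norm\psi$ for every $t$. Green's formula gives
\begin{equation}\label{dual}
\pair{Wf,\psi}=\int_0^T\!\!\int_\Gamma f(t)\,\p_\nu w(T-t)\,dS_g\,dt .
\end{equation}
In particular $W$ is bounded from $L^2$ to $L^2$.

The Blagoveshchenskii identity, see e.g.\ \cite{KKL}, can be written for
$f,h\in C_0^\infty((0,T)\times\Gamma)$ as
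\[
2\pair{Wf,Wh}=\int_0^T\!\!\int_\Gamma h_1\,\Lambda_gf\,dt
-\int_0^{2T}\!\!\int_\Gamma f_1\,\Lambda_gh\,dt,\qquad
h_1(t)=\int_t^Th,\quad f_1(t)=\int_0^{\min(t,2T-t)}f .
\]
Here $f_1\in C_0^\infty((0,2T)\times\Gamma)$. In the first integral we may
extend $h_1$ as a constant to $t<0$, cut it off in $(-T/2,0)$, and
translate it together with $f$ by $T/2$. Consequently
\begin{equation}\label{gram}
|\pair{Wf,Wh}_g-\pair{\tilde Wf,\tilde Wh}_{\tg}|
\le C\norm{\Lambda_{\tg}-\Lambda_g}\norm f_{H^\kappa}\norm h_{H^\kappa}.
\end{equation}

\section{The cost of the control problems}

Fix $r\in(0,1)$ such that $8r$ is less than the injectivity radii of the
extended metrics. In this section constants may depend on $r$, and
distances are measured in $\hat M$. Let $G_\sigma$ be the centred Gaussian
density on $\R$ with variance $\sigma$, and write $u_\sigma=G_\sigma*u$,
the convolution being in time. We recall that
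\begin{equation}\label{gauss}
G_\sigma*G_{\sigma'}=G_{\sigma+\sigma'},\qquad
\int_{|t|>t_1}G_\sigma\,dt\le2e^{-t_1^2/2\sigma},\qquad
\|G_\sigma^{(j)}\|_{L^1}\le(j/\sigma)^{j/2}.
\end{equation}
We use the truncated double cones
\[
D_R(x_0,L)=\{(t,x):\ |t|+d(x,x_0)<L,\ d(x,x_0)<R\}.
\]

\subsection{A local step in a Lorentz frame}

Let $R\le4r$. Put $\rho=R-d(x,x_0)$, and let $\omega\in S^{n-1}$ be the
angular variable about $x_0$. Then $D_R(x_0,R)=\{|t|<\rho\}$. For
$p=(t,\rho)$ in this cone define
\[
a(p)=\sqrt{\rho^2-t^2},\qquad\ell(p)=a(p)^2/\rho,
\]
so that $\rho-|t|\le\ell(p)\le\min(\rho,2(\rho-|t|))$. If $\mathcal J$ is
the volume density relative to $d\rho\,d\omega$, then
\[
\mathcal J^{1/2}\Delta_g\mathcal J^{-1/2}=\p_\rho^2-A(\rho)+q .
\]
Here $A(\rho)\ge0$ is the divergence form operator of the metric of the
geodesic sphere, symmetric on $L^2(S^{n-1},d\omega)$. Where
$d(x,x_0)\ge r/2$, the function $q$ is bounded and $\pm A'\le CA$ in the
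sense of quadratic forms.

Fix $p=(t_0,\rho_0)$ with $\rho_0\le R-r$, and write $a=a(p)$,
$\ell=\ell(p)$ and $b=t_0/\rho_0\in(-1,1)$. We introduce coordinates
$(X,Y)$ centred at $p$ by
\[
t=t_0(1+X)+\rho_0Y,\qquad\rho=\rho_0(1+X)+t_0Y .
\]
A direct computation gives
\begin{equation}\label{boost}
\rho^2-t^2=a^2\big((1+X)^2-Y^2\big),\quad
\p_X^2-\p_Y^2=a^2(\p_\rho^2-\p_t^2),\quad
Z:=\ell\p_t=\p_Y-b\p_X .
\end{equation}
Let $0<m\le10^{-3}$. At points $p'$ with $|X|\le2m$ and $|Y|\le2\sqrt m$
we are inside the cone, $d(x,x_0)\ge r/2$, and
$\ell/2\le\ell(p')\le2\ell$. Define
\begin{gather*}
Q=\{|X|<m,\ |Y|<\sqrt m\},\qquad
Q_+=\{m/2\le X\le m,\ |Y|\le\sqrt m/2\},\\
P=\p_X^2-\p_Y^2-\mathcal A,\qquad\mathcal A=a^2A(\rho),\qquad
\phi=X+\frac{X^2}{8m}-6Y^2 .
\end{gather*}
On $Q$ we have $3/4\le\phi_X\le5/4$, $|\phi_Y|\le1/2$ and $\phi\le9m/8$.
Moreover,
\begin{equation}\label{negative}
\phi\le-3m/8\quad\text{at the points of $Q$ where }X\le-m/2
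\text{ or }|Y|\ge\sqrt m/2 .
\end{equation}
Unlabelled norms in this subsection are those of $L^2(dX\,dY\,d\omega)$.

\begin{lemma}\label{lem_carleman}
There is $C_1$, independent of $m$ and $p$, such that for all small $m$,
all $\tau\ge1$ and all real $w\in H^2$ compactly supported in
$Q\times S^{n-1}$,
\[
\frac{\tau^3}{4m}\norm w^2\le\|e^{\tau\phi}Pe^{-\tau\phi}w\|^2
+C_1\tau\norm{Zw}^2 .
\]
\end{lemma}

\begin{proof}
Put $\beta=1/(4m)$ and $\mathsf L=\phi_X\p_X-\phi_Y\p_Y$. The symmetric
and antisymmetric parts of $e^{\tau\phi}Pe^{-\tau\phi}$ are
$\mathsf S=P+\tau^2(\phi_X^2-\phi_Y^2)$ and
$\mathsf T=-2\tau\mathsf L-\tau(\beta+12)$. As
$[\mathsf S,\mathsf T]=2\tau[\mathsf L,\mathsf S]$,
\begin{align*}
\norm{(\mathsf S+\mathsf T)w}^2\ge{}&\norm{\mathsf Sw}^2
+4\beta\tau\norm{w_X}^2-48\tau\norm{w_Y}^2\\
&-2\tau\pair{[\mathsf L,\mathcal A]w,w}
+\tau^3\int(4\beta\phi_X^2-48\phi_Y^2)w^2 .
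\end{align*}
We have $[\mathsf L,\mathcal A]=(\mathsf L\rho)a^2A'$ and
$|\mathsf L\rho|\le7r$. Hence
$\pair{[\mathsf L,\mathcal A]w,w}\le C_0\pair{\mathcal Aw,w}$, with $C_0$
independent of $m$ and $p$. The definition of $\mathsf S$ gives
\[
\pair{\mathcal Aw,w}\le\norm{\mathsf Sw}\norm w+\norm{w_Y}^2
+2\tau^2\norm w^2 .
\]
Therefore
\[
\norm{(\mathsf S+\mathsf T)w}^2\ge4\beta\tau\norm{w_X}^2
-(48+2C_0)\tau\norm{w_Y}^2
+\big(\tfrac94\beta-12-4C_0-C_0^2\big)\tau^3\norm w^2 .
\]
By (\ref{boost}), $\norm{w_Y}^2\le2\norm{Zw}^2+2\norm{w_X}^2$. The claim
follows for large $\beta$, with $C_1=96+4C_0$.
\end{proof}

The term with $Zw$ can be absorbed when $w$ is built from a time average.

\begin{lemma}\label{lem_local}
One can fix $m$ and $C_2,c_2>0$, independently of $p$, so that the
following holds. Let $\norm u_{W^{2,\infty}(\R\times B(x_0,R))}\le1$, let
$\sigma>0$, and put $k=\lfloor m^2\ell^2/(256\sigma)\rfloor$. If
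\[
|u_\sigma|\le3e^{-8k}\ \text{ on }Q_+\times S^{n-1},\qquad
|\Box u_\sigma|\le e^{-2k}\ \text{ on }Q\times S^{n-1},
\]
then $|u_\sigma|\le C_2e^{-c_2k}$ on $\{p\}\times S^{n-1}$.
\end{lemma}

\begin{proof}
We may assume that $u$ is real and that $k$ is large. Take cutoffs
$\chi_k\in C_0^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$, with
$|\chi_k^{(j)}|\le(C'k)^j$ for $j\le k$, where $C'$ is an absolute
constant \cite[Theorem 1.4.2]{Ho}. Put
\[
\tau=k/m,\qquad\chi=\chi_k(X/m)\chi_k(Y/\sqrt m),\qquad
V=\mathcal J^{1/2}u_\sigma,\qquad w=\chi e^{\tau\phi}V .
\]
For $j\le k$ we have on $Q\times S^{n-1}$
\[
|Z^j\chi|\le(2C'\tau)^j,\qquad|Z^jV|\le C(23\tau)^j,\qquad
|Z^je^{\tau\phi}|\le\tau^je^{4k}.
\]
The second bound follows from (\ref{gauss}) and
$\ell^2/\sigma\le512k/m^2$. The third is Cauchy's estimate on a disc of
radius $m$ in the direction $Z$. Indeed, $|Z\phi|\le2$ and
$|Z^2\phi|\le1/m$, so $\operatorname{Re}\phi\le4m$ on that disc. By the
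Leibniz rule, $\norm{Z^kw}\le C(e^{-1}C_3\tau)^k$ with an \emph{absolute}
constant $C_3$. Plancherel's theorem and the inequality
$|\xi|\le C_3\tau+(C_3\tau)^{1-k}|\xi|^k$ now give
\[
\norm{Zw}\le C_3\tau\big(\norm w+Ce^{-k}\big).
\]
We fix $m$ so small that Lemma \ref{lem_carleman} applies and
$1/(4m)\ge2C_1C_3^2+1$. Then
\begin{equation}\label{absorbed}
\tau^3\norm w^2\le\|e^{\tau\phi}P(\chi V)\|^2+C\tau^3e^{-2k}.
\end{equation}

From now on constants may depend on $m$. We have
\[
P(\chi V)=-a^2q\chi V-a^2\chi\mathcal J^{1/2}\Box u_\sigma+[P,\chi]V .
\]
The function $V$ is bounded in $W^{2,\infty}$ in the variables
$(X,Y,\omega)$, uniformly in $p$. Interpolation on the rectangle $Q_+$
gives $|V|+|V_X|+|V_Y|\le Ce^{-4k}$ there. Outside $Q_+$ the coefficients
of $[P,\chi]$ are supported where (\ref{negative}) holds. Since
$\tau\phi\le9k/8$ on $Q$, we get
\[
\|e^{\tau\phi}P(\chi V)\|\le C\norm w+Ck^2e^{-3k/8}.
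\]
For large $k$, (\ref{absorbed}) yields $\norm w\le Ce^{-k/4}$. On
$\{|X|,|Y|\le m/10\}$ we have $\chi=1$ and $\phi\ge-m/8$, so the $L^2$
norm of $V$ over this set is at most $Ce^{-k/8}$. Interpolation with the
Lipschitz bound for $V$ gives the pointwise estimate.
\end{proof}

\subsection{Unique continuation up to the light cone}

\begin{theorem}\label{th_uc}
There are $N_0,\delta_0>0$ with the following property. Let $g\in\G$,
$x_0\in\hat M$, $r\le R\le4r$, $L>0$, $0<\delta<\delta_0$ and
$\lambda\ge1$. Suppose that
$\norm u_{W^{2,\infty}(\R\times B(x_0,R))}\le1$ and
\[
|u|\le\exp(-\delta^{-N_0}\lambda)\ \text{ on }D_r(x_0,L),\qquad
|\Box u|\le\exp(-\delta^{-N_0}\lambda)\ \text{ on }D_R(x_0,L).
\]
Then, with $\sigma=\delta^3/\lambda$, we have $|u_\sigma|\le e^{-\lambda}$
on $D_{R-\delta}(x_0,L-\delta)$.
\end{theorem}

\begin{proof}
Put $R'=\min(R,L)$. The translates of the full cone $D_{R'}(x_0,R')$ by
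times $|t|\le L-R'$ lie in $D_R(x_0,L)$, and the corresponding translates
of $D_{R'-\delta}(x_0,R'-\delta)$ cover $D_{R-\delta}(x_0,L-\delta)$. So
we may assume $L=R\le4r$.

Write $\lambda_*=\delta^{-N_0}\lambda$. We show that there are
$C_4,c_4,N_1>0$ such that, for all $p$ in the cone and all $\omega$,
\begin{equation}\label{claim}
|u_\sigma(p,\omega)|\le C_4\,e^{-c_4\ell(p)^2/\sigma}\qquad\text{whenever}
\qquad\ell(p)^2/\sigma\le\lambda_*\,(a(p)/R)^{N_1}.
\end{equation}
If $\rho>R-r$, the hypothesis on $u$ and (\ref{gauss}) give
$|u_\sigma|\le e^{-\lambda_*}+2e^{-\ell^2/8\sigma}\le3e^{-\ell^2/8\sigma}$.
Fix $C_4\ge3$ and $c_4\le1/8$ so that the conclusion of Lemma
\ref{lem_local} implies the bound in (\ref{claim}). Enlarge $C_4$ so that
the bound is trivial when the integer $k$ of that lemma is less than a
constant $k_0\ge1$, chosen below. Then fix $H>1$ with
$C_4e^{-c_4Hk}\le e^{-8k}$ for all $k\ge1$, and fix $N_1$ with
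$(1+m/8)^{N_1/2}\ge4H$.

We prove (\ref{claim}) for $a(p)^2>R^2(1+m/8)^{-j}$ by induction on $j$.
For $j=0$ this set is empty. In the induction step we may assume
$\rho\le R-r$ and $k\ge k_0$. Let $p'$ be obtained from a point of $Q_+$
by a time shift of size at most $m\ell/4$. At $p'$ we have $X\ge m/4$ and
$|Y|\le\sqrt m/2+m/4$, so (\ref{boost}) gives
$a(p')^2\ge(1+m/8)a(p)^2$. Thus $p'$ is covered by the induction
hypothesis. The variance $\sigma/H$ is admissible at $p'$, because
\[
H\ell(p')^2/\sigma\le4H\ell^2/\sigma\le\lambda_*\,(a(p')/R)^{N_1}.
\]
As $\ell(p')^2/\sigma\ge k$, it follows that
$|u_{\sigma/H}(p',\omega)|\le e^{-8k}$. Now
$u_\sigma=G_{\sigma-\sigma/H}*u_{\sigma/H}$, and this kernel has mass at
most $2e^{-8k}$ outside $|t|\le m\ell/4$. Hence $|u_\sigma|\le3e^{-8k}$ on
$Q_+\times S^{n-1}$.

The same shifts keep $Q$ inside the cone, and $8k\le\lambda_*$. So
$|\Box u_\sigma|\le Ce^{-8k}\le e^{-2k}$ on $Q\times S^{n-1}$, if $k_0$ is
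large enough in terms of this $C$. Lemma \ref{lem_local} completes the
induction.

Finally, if $\rho-|t|>\delta$, then $a(p)\ge\delta$ and
$\delta\le\ell(p)\le R$. For $N_0=N_1+4$ and small $\delta$ we may use
(\ref{claim}) with $\sigma=\delta^3/\lambda$. It gives
$|u_\sigma|\le C_4e^{-c_4\lambda/\delta}\le e^{-\lambda}$.
\end{proof}

Suppose that the hypotheses hold with a small $\epsilon$ on the right-hand
sides. Taking $\lambda=1/\delta=|\log\epsilon|^{1/(N_0+1)}$ and using the
Lipschitz bound for $u$, we obtain
\[
|u|\le C|\log\epsilon|^{-1/(N_0+1)}\quad\text{on all of }D_R(x_0,L).
\]

\subsection{Approximate controls}

Let $\Gamma_0\subset\Gamma$ be compact, and let $r_1>0$ be so small that
$\Gamma$ contains the closed $r_1$-neighbourhood of $\Gamma_0$ in $\p M$.
For $y\in\Gamma_0$ put
\[
S(y,L)=\{(t,z):\ 0<T-t<L-|z-y|^2,\ |z-y|<r_1\}.
\]
We now take $r$ small in terms of $\G$, $s_*$ and $r_1$.

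\begin{definition}\label{def_access}
Let $S\subset(0,T)\times\Gamma$ be open and $0<\eta<r$. A point $x\in M$
with $d(x,\p M)\ge\eta$ is \emph{$\eta$-accessible from $S$} if there are
$y\in\Gamma_0$ and a unit speed path $\gamma:[0,L_0]\to M$ such that
\begin{itemize}
\item[(i)] $\gamma(s)=\gamma_y(s)$ for $s\le4r$, and
$d(\gamma(s),\p M)\ge4r$ for $s\ge4r$;
\item[(ii)] $d(x,\gamma(L_0))\le4r-\eta$, and $S(y,L)\subset S$ for
$L=L_0+d(x,\gamma(L_0))+\eta$.
\end{itemize}
\end{definition}

We pass from unique continuation to controls by duality, following
\cite{Ro95}.

\begin{proposition}\label{prop_control}
There is $N$ such that the following holds for all small $\eta$, all
$g\in\G$ and all $S$. If $\varphi\in H_0^1(M)$ vanishes outside the set of
points that are $\eta$-accessible from $S$, then there is
$f\in C_0^\infty(S)$ with
\[
\norm{Wf-\varphi}_{L^2}\le\eta^2\norm\varphi_{H^1},\qquad
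\norm f_{H^\kappa}\le\exp(\eta^{-N})\norm\varphi_{H^1}.
\]
\end{proposition}

\begin{proof}
Put $I=\lceil T/r\rceil+1$ and $\delta=\eta/(4I+4)$. Define
\[
\lambda_j=\delta^{-2-(I+1-j)N_0},\qquad\sigma_j=\delta^3/\lambda_j,\qquad
\lambda_*=\lambda_0^2,\qquad\sigma_*=\eta^2/\lambda_*,
\]
and $\sigma=\sigma_*+\sigma_1+\dots+\sigma_{I+1}$. For small $\eta$ we
have $\sigma\le\eta^5$. Let $\norm\psi_{L^2}=1$, and write $|\psi|_S$ for
the supremum of $|\pair{Wf,\psi}|$ over $f\in C_0^\infty(S)$ with
$\norm f_{H^\kappa}\le1$. We claim that
\begin{equation}\label{observe}
|\psi|_S\le e^{-\lambda_*}\quad\Longrightarrow\quad
|(e^{\sigma\Delta/2}\psi)(x)|\le\eta^3\ \text{ at every
$\eta$-accessible }x .
\end{equation}
Since $\|(1-e^{\sigma\Delta/2})\varphi\|\le\sqrt\sigma\norm{\nabla\varphi}$,
this implies for all $\psi\in L^2(M)$ that
\[
|\pair{\varphi,\psi}|\le\norm\varphi_{H^1}
\big(\tfrac12\eta^2\norm\psi+e^{\lambda_*}|\psi|_S\big).
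\]
By the Hahn--Banach theorem, $\varphi$ then lies in the closure of the
convex set of sums $Wf+e$ with $f\in C_0^\infty(S)$,
$\norm f_{H^\kappa}\le e^{\lambda_*}\norm\varphi_{H^1}$ and
$\norm e\le\frac12\eta^2\norm\varphi_{H^1}$. As $\lambda_*\le\eta^{-N}$
for a fixed $N$, the proposition follows. It remains to prove
(\ref{observe}). Let $y,\gamma,L_0,L$ be as in Definition
\ref{def_access}, and put $L'=L-\eta/4$.

\emph{Boundary values.} Let $w$ be as in (\ref{dual}). The function
$w_{\sigma_*}$ is $e^{\sigma_*\Delta/2}w$, so elliptic regularity bounds
each of its $C^l$ norms by a power of $\lambda_*$. Consider a point
$(t_0,z_0)$ of
\[
\Xi=\{(t,z):\ |t|\le L'-|z-y|^2,\ |z-y|\le r_1/2\}.
\]
On the cylinder $\{0<t<|t_0|+\eta/8,\ |z-z_0|<c\eta\}$, the function
$\p_\nu w$ is $O(e^{-\lambda_*})$ in $H^{-\kappa}$ by (\ref{dual}), and it
is $O(1)$ in $L^2$. By interpolation it is
$O(\lambda_*^Ce^{-c\lambda_*})$ in $H^{-1}$. It is odd in $t$, and an odd
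test function restricts to an element of $H_0^1$ on the half cylinder. So
the $H^{-1}$ bound holds on the doubled cylinder $|t|<|t_0|+\eta/8$. By
(\ref{gauss}), a bound of the same form holds for $\p_\nu w_{\sigma_*}$ in
a $c\eta$-neighbourhood of $(t_0,z_0)$. Interpolating with the $C^l$
bounds, we find that $\p_\nu w_{\sigma_*}$ and its derivatives up to order
three are $O(\lambda_*^Ce^{-c\lambda_*})$ on $\Xi$.

\emph{Extension by zero.} Let
$v=\p_tw_{\sigma_*}=\cos(t\sqrt{-\Delta})e^{\sigma_*\Delta/2}\psi$. Take
$\chi\in C_0^\infty(-1/4,1/4)$ equal to $1$ near $0$, and put
\[
u=\lambda_*^{-C}\big(v-x_n\chi(x_n/\eta)\,\p_\nu v(t,z)\big)\ \text{ in }M,
\qquad u=0\ \text{ in }\hat M\setminus M .
\]
The Cauchy data of $u$ vanish on $\p M$, so $\norm u_{W^{2,\infty}}\le1$
for a suitable $C$. Moreover, $\Box u$ is supported in
$0\le x_n\le\eta/4$, and $|\Box u|\le e^{-\lambda_0}$ when $(t,z)\in\Xi$.

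\emph{Propagation along the path.} Extend $\gamma$ by $\gamma_y$ to
$[-r,0]$. Choose $-r=s_0\le\dots\le s_I=L_0$ with gaps at most $r$, and
put $p_j=\gamma(s_j)$ and $R=4r-\eta/2$. Then $u=0$ over $B(p_0,r)$. We
check that $|\Box u|\le e^{-\lambda_0}$ on each $D_R(p_i,L'-s_i)$. If
$s_i\ge4r$, then $B(p_i,R)$ misses the support of $\Box u$. If $s_i<4r$
and $(t,x')$ is a point of this set with $x'=(z,x_n)$ and $x_n\ge0$, then
$d(x',p_0)<9r$ and $|t|<L'+r-d(x',p_0)$. For small $r$, (\ref{defect})
gives $d(x',p_0)\ge r+|z-y|^2$, and $|z-y|\le Cr\le r_1/2$. Hence
$(t,z)\in\Xi$.

Let $u^0=u$ and $u^{j+1}=(u^j)_{\sigma_{j+1}}$. By induction on $j\le I$,
\[
|u^j|\le e^{-\lambda_j}\text{ on }D_r(p_j,L'-s_j-j\delta),\qquad
|\Box u^j|\le e^{-\lambda_j}\text{ on }D_R(p_i,L'-s_i-j\delta)
\text{ for all }i .
\]
Indeed, the second bound passes to $j+1$ by (\ref{gauss}). Theorem
\ref{th_uc} gives $|u^{j+1}|\le e^{-\lambda_{j+1}}$ on
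$D_{R-\delta}(p_j,L'-s_j-(j+1)\delta)$. For $j<I$ this set contains the
next set in the first bound. For $j=I$ it contains $(0,x)$, by (ii).
Finally,
$u^{I+1}(0,x)=\lambda_*^{-C}(e^{\sigma\Delta/2}\psi)(x)$ and
$\lambda_*^Ce^{-\delta^{-2}}\le\eta^3$. This proves (\ref{observe}).
\end{proof}

\section{Comparison of information in the interior}

Let $g,\tg\in\G$ and $\norm{\Lambda_{\tg}-\Lambda_g}\le\epsilon$, with
$\epsilon>0$ small. We compare the wave fields of the two metrics at
points with the same semi-geodesic coordinates $(y,s_0)$. We use a
quantitative form of the wave cap localization of \cite{BKLS,HKO}; the
link between control costs and stability is also the theme of \cite{FO2}.
Two settings are treated at once.
\begin{itemize}
\item[(P)] $\Sigma$ is semi-geodesic for all metrics in $\G$, and
$(y,s_0)$ lies in a fixed column $K=B\times[0,s_K]$.
\item[(F)] $\Gamma=\p M$, and $s_*\le s_0=d(\gamma_y(s_0),\p M)<T$.
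\end{itemize}
In (F) nothing is assumed about $\tilde\gamma_y$, and we take
$\Gamma_0=\p M$. In (P) we choose $r_2>0$ so that
$K'=\Gamma_0\times[0,s_K+r_2]\subset\Sigma$, where $\Gamma_0$ is the
closed $r_2$-neighbourhood of $B$, and we take $r_1\le r_2/2$. For small
$r$, all normal geodesics in $K'$ satisfy (i) of Definition
\ref{def_access}, by compactness. In (F), condition (i) holds for all
geodesics that minimize the distance to $\p M$.

We fix $r$ small enough for this and for the proof of Lemma
\ref{lem_cap}. With $N$ from Proposition \ref{prop_control}, define
$\eta,\delta,\theta$ by
\begin{equation}\label{scales}
\epsilon=\exp(-\eta^{-N-1}),\qquad\eta=\delta^{n+3},\qquad
\delta=\theta^{n+3}.
\end{equation}
Thus $\theta$ is a fixed negative power of $|\log\epsilon|$. Suppose for
now that $s_0\ge3\theta$, and put
\[
s=s_0-\theta,\qquad x=\gamma_y(s),\qquad\tilde x=\tilde\gamma_y(s),\qquad
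S'=(T-s+2\delta,T)\times\Gamma .
\]
Call $x'\in M$ \emph{exceptional} if $\tilde d(x',\p M)\ge\eta$, if
\begin{equation}\label{reach}
\tilde d(x',z)\le s+3\delta-|z-y|^2\quad\text{for some $z\in\p M$ with }
|z-y|<r_1,
\end{equation}
and if $x'$ is not $\eta$-accessible from $S'$ for the metric $\tg$.

\begin{lemma}\label{lem_cap}
Every exceptional point $x'$ lies within distance $C\sqrt\delta$ of
$\tilde x$. In case \textup{(F)}, also
$|\tilde d(x',\p M)-s|\le3\delta$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a shortest unit speed path in $(M,\tg)$ from $z$ to $x'$,
and let $L\le s+3\delta-|z-y|^2$ be its length.

Consider (P). If $\gamma$ stays in $\Phi_{\tg}(K')$, write
$x'=\Phi_{\tg}(y',s')$. By (\ref{defect}),
$s'\le s+3\delta-c|y'-y|^2$. Also $s'>s-3\delta$, since otherwise $x'$
would be accessible along $\tilde\gamma_{y'}$. These two inequalities give
the claim.

If $\gamma$ leaves $\Phi_{\tg}(K')$, it first does so over a point
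$y'\in\Gamma_0$ with $|y'-z|\ge r_2/2$. Replace the part before the exit
by a segment of $\tilde\gamma_{y'}$. By (\ref{defect}) we obtain a path
from $y'$ to $x'$ of length at most $s-c_1$, where $c_1>0$ does not depend
on $r$. Apply to it the map that sends $(z,x_n)$ to $(z,4r)$ when
$x_n<4r$ and fixes all other points. This increases lengths by a factor of
at most $1+Cr$, and it moves $x'$ by at most $4r-\eta$. Precede the new
path by $\tilde\gamma_{y'}|_{[0,4r]}$. The result satisfies Definition
\ref{def_access}, with total time at most $s-c_1+Cr$. For $r$ small in
terms of $c_1$, this makes $x'$ accessible from $S'$, a contradiction.

Consider (F). We have $\tilde d(x',\p M)>s-3\delta$, since otherwise $x'$
would be accessible along a shortest normal geodesic. Hence
$|L-s|\le3\delta$, $|z-y|^2\le6\delta$ and
$\tilde d(\gamma(t),\p M)\ge t-6\delta$. For $t>6\delta$ the path is
therefore an interior geodesic. In the collar,
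$\int_0^{s_*/4}(1-\dot x_n)\,dt\le6\delta$, so there is
$t_1\in[s_*/8,s_*/4]$ with $1-\dot x_n(t_1)\le C\delta$. Together with
(\ref{defect}), this shows that $(\gamma,\dot\gamma)(t_1)$ is within
$C\sqrt\delta$ of $(\tilde\gamma_y,\dot{\tilde\gamma}_y)(t_1)$. The
geodesic flow of $\hat M$ is uniformly Lipschitz for times up to $T$, and
the claim follows.
\end{proof}

Fix finitely many real sources $f_j\in\F$ and let $F_g=(W_gf_j)_j$.

\begin{proposition}\label{prop_wedge}
In case \textup{(F)}, assume that $|F_g|\ge c$ on $M$. In both cases,
\begin{equation}\label{wedge}
|F_g(\gamma_y(s_0))\wedge F_{\tg}(\tilde\gamma_y(s_0))|\le C\theta .
\end{equation}
In case \textup{(F)}, the point $\tilde\gamma_y(s_0)$ lies in $M$, at
$\tg$-distance $s_0+O(\theta)$ from $\p M$.
\end{proposition}

\begin{proof}
If $s_0<3\theta$, both vectors are within $C\theta$ of $(f_j(T,y))_j$. So
let $s_0\ge3\theta$. Consider the box of points
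$x'=\exp_x(\alpha\dot\gamma_y(s)+\xi)$ with $\xi\perp\dot\gamma_y(s)$,
$|\alpha|<c\delta$ and $|\xi|^2<c\delta\theta$. Near $x$, the distance
functions from $\gamma_y(s\pm\theta)$ have Hessians of size $O(1/\theta)$.
For small $c$ it follows that
\[
d(x',\gamma_y(s\pm\theta))\le\theta+\delta .
\]
With the plus sign this gives $d(x',\Gamma)\ge s-\delta$. With the minus
sign it shows that $x'$ is $\eta$-accessible from $S(y,s+2\delta)$. Choose
$\varphi\ge0$ supported in the box, with integral $1$ and
\[
\norm\varphi\le C\delta^{-(n+1)/4}\theta^{-(n-1)/4}\le C\delta^{-n/2},
\qquad\norm\varphi_{H^1}\le C\delta^{-1-n/2}.
\]
Proposition \ref{prop_control} gives $f\in C_0^\infty(S(y,s+2\delta))$
with $\norm{Wf-\varphi}\le\eta$.

Let $f_0$ be a linear combination of the $f_j$ with bounded coefficients.
Let $\mathcal C$ be the $\sqrt\delta$-neighbourhood of the set of
exceptional points, and let
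\[
E=\operatorname{supp}\tilde Wf\setminus
\big(\mathcal C\cup\{\tilde d(\cdot,\p M)<2\eta\}\big).
\]
By finite speed of propagation, all points within distance $\eta$ of $E$
satisfy (\ref{reach}). They are not exceptional, so they are accessible
from $S'$. Take a cutoff $0\le\chi\le1$ supported among these points, with
$\chi=1$ on $E$ and $|\nabla\chi|\le C/\eta$. Proposition
\ref{prop_control}, now for $\tg$, gives $h\in C_0^\infty(S')$ with
$\|\tilde Wh-\chi\tilde Wf_0\|\le C\eta$. Since $Wh$ is supported where
$d(\cdot,\Gamma)\le s-2\delta$, we have $\pair{\varphi,Wh}=0$.

The $H^\kappa$ norms of $f$ and $h$ are at most
$C\eta^{-1}\exp(\eta^{-N})$. By (\ref{gram}) and (\ref{scales}), the inner
products of the waves generated by $f$ and $h$ agree for the two metrics
up to $\eta^2$. In particular $\|\tilde Wf\|\le C\norm\varphi$ and
$\norm{Wh}\le C$. With errors of size $O(\eta\norm\varphi)$ at each step,
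\[
\pair{\tilde Wf,\chi\tilde Wf_0}\approx\pair{\tilde Wf,\tilde Wh}
\approx\pair{Wf,Wh}\approx\pair{\varphi,Wh}=0 .
\]
Cutting off $f_0$ in a time interval of length $\eta$ near $t=T$ changes
it by $O(\sqrt\eta)$ in $L^2$, and gives a source of size
$O(\eta^{-\kappa})$ in $H^\kappa$. So (\ref{gram}) also yields
\[
\pair{\varphi,Wf_0}=\pair{\tilde Wf,\tilde Wf_0}+O(\sqrt\eta\norm\varphi).
\]
The function $(1-\chi)\tilde Wf$ vanishes outside $\mathcal C$ and the
boundary layer of width $2\eta$. Moreover,
$\pair{\varphi,Wf_0}=Wf_0(x)+O(\theta)$ and
$\sqrt\eta\norm\varphi\le C\theta$. Combining these facts,
\begin{equation}\label{pointwise}
|Wf_0(x)|\le C\theta+C\delta^{-(n+1)/4}\theta^{-(n-1)/4}
\|\tilde Wf_0\|_{L^2(\mathcal C)} .
\end{equation}

In case (F) the set $\mathcal C$ is not empty, for otherwise
$|F_g(x)|\le C\theta$. Lemma \ref{lem_cap} then gives the assertion on
$\tilde\gamma_y(s_0)$, and shows that $\tilde x\in M$. In both cases, take
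$f_0=\tilde Wf_j(\tilde x)\,f_i-\tilde Wf_i(\tilde x)\,f_j$. Then
$\tilde Wf_0(\tilde x)=0$, and Lemma \ref{lem_cap} gives
$\|\tilde Wf_0\|_{L^2(\mathcal C)}\le C\delta^{1/2+n/4}$. The last term in
(\ref{pointwise}) is thus at most
$C\delta^{1/4}\theta^{-(n-1)/4}=C\theta$. This proves
$|F_g(x)\wedge F_{\tg}(\tilde x)|\le C\theta$, and (\ref{wedge}) follows
because $s_0-s=\theta$.
\end{proof}

\section{Stability with internal data}

We recall the standard geometric optics construction. Let $\Sigma$ be
semi-geodesic for $g$, let $(y,s)\in\Sigma$, and let
$\psi_0\in C^\infty(\p M)$ be real and small in $C^2$. Near
$\{y\}\times[0,s]$, the equation $|d\psi|_g=1$ has a smooth solution with
$\psi|_{s=0}=\psi_0$ and $\p_s\psi>0$. Let $a_0\in\F$ be supported near
$(T-s,y)$, and put $f_\lambda=e^{i\lambda(t-\psi_0)}a_0$. Then, as
$\lambda\to\infty$,
\begin{equation}\label{go}
L_gf_\lambda=e^{i\lambda(T-\psi)}\big(a+O(\lambda^{-1})\big)
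\end{equation}
near the segment, with all derivatives of the remainder, and
$L_gf_\lambda=O(\lambda^{-\infty})$ elsewhere. The amplitude $a$ is
obtained by transporting $a_0$ along the gradient lines of $\psi$. If
$a_0$ vanishes near $t=T$, the transport equation gives
$\int|a|^2dV_g=\iint|a_0|^2\p_s\psi\,dS_g\,dt$.

Our first theorem is an analogue for internal data of a phenomenon found
for the D-to-N map by Bao and Zhang \cite{BZ} and by Stefanov, Uhlmann and
Vasy \cite{SUV}. It needs no a priori bounds. Both $L^2$ norms are taken
with the measures defined by $g$.

\begin{theorem}\label{th_gap}
Let $\Sigma$ be semi-geodesic for two smooth metrics $g$ and $\tg$. If
\[
\norm{L_{\tg}-L_g}_{L^2((0,T)\times\Gamma)\to L^2(\Sigma)}<1,
\]
then $\Phi_{\tg}^*\tg=\Phi_g^*g$ on $\Sigma$.
\end{theorem}

\begin{proof}
Otherwise there are $(y,s)\in\Sigma$ with $s>0$ and
$\zeta\in C^\infty(\p M)$ such that $|d\zeta|_h\ne|d\zeta|_{\tilde h}$ at
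$(y,s)$. Take $\psi_0=\beta\zeta$ with $\beta$ small. The two eikonal
equations give
\[
\p_s(\psi-\tilde\psi)=\tfrac12\beta^2
\big(|d\zeta|_{\tilde h}^2-|d\zeta|_h^2\big)+O(\beta^3),
\]
which does not vanish in a fixed neighbourhood of $(y,s)$. If $a_0$ has
small support and $\beta$ is small, then $a$ is supported in this
neighbourhood. By (\ref{go}) and non-stationary phase,
$\pair{L_gf_\lambda,L_{\tg}f_\lambda}\to0$. Therefore
\[
\liminf_{\lambda\to\infty}\norm{(L_{\tg}-L_g)f_\lambda}^2\ge\norm a^2
=(1-O(\beta^2))\norm{a_0}^2 .
\]
Letting $\beta\to0$ shows that the operator norm is at least $1$.
\end{proof}

When $\tg$ ranges over a set of uniformly positive metrics bounded in
$C^2$, the Jacobi equation bounds $\Phi_{\tg}^*\tg$ in $C^0$. Theorem
\ref{th_gap} then bounds $\Phi_{\tg}^*\tg-\Phi_g^*g$ in $C^0$, and so in
$H^{-2}$, by a multiple of the first term in (\ref{theirs}). This is the
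estimate of \cite{HKO}, without observability or closeness.

To use finitely many sources, we read off the coefficients of $\Delta_g$
from the jets of solutions, as Bal and Uhlmann \cite{BU} do for elliptic
equations.

\begin{lemma}\label{lem_jets}
Let $U$ consist of $\Gamma$ and the interior points $x$ with
$d(x,\Gamma)<T$. For $x\in U$, every $2$-jet at $x$ is the jet of $Wf$ for
some $f\in\F$. For distinct $x,x'\in U$, the map
$f\mapsto(Wf(x),Wf(x'))$ is onto $\R^2$.
\end{lemma}

\begin{proof}
Let $\psi$ be a distribution supported at one or two interior points of
$U$, and suppose that it annihilates $Wf$ for all $f\in\F$. Define $w$ as
in (\ref{dual}). Then $\p_\nu w=0$ on $(0,T)\times\Gamma$. As $w$ is odd
in $t$ and vanishes near $\{0\}\times\p M$, its Cauchy data vanish on
$(-T,T)\times\Gamma$. Tataru's theorem \cite{Ta}, see
\cite[Theorem 3.16]{KKL}, states that a smooth solution with this property
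vanishes where $|t|+d(\cdot,\Gamma)<T$. Applying it to time mollifications
of $w$ gives $\psi=\p_tw(0)=0$. This proves both claims at interior
points.

Let $x\in\Gamma$, and suppose that a non-zero functional on $2$-jets at
$x$ annihilates every $Wf$. Apply it to (\ref{go}) with $s=0$ and
$a_0(T,x)=1$. Its part of highest order is a homogeneous polynomial that
must vanish at $d\psi(x)$. These covectors fill an open subset of the unit
sphere, which is a contradiction. Finally, if $x\in\Gamma$ and $x'\ne x$,
a source concentrated near $(T,x)$ gives the values $(1,0)$, and some
source has $Wf(x')\ne0$ by the first claim.
\end{proof}

\begin{theorem}\label{th_finite}
Let $\Sigma$ be semi-geodesic for all metrics in $\G$, and let $\Omega$ be
open and relatively compact in $\Sigma$. There are $f_1,\dots,f_J\in\F$
such that, for every integer $l\ge-2$ and all $g,\tg\in\G$,
\[
\norm{\Phi_{\tg}^*\tg-\Phi_g^*g}_{H^l(\Omega)}\le C_l\sum_{j=1}^J
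\Big(\norm{(L_{\tg}-L_g)f_j}_{H^{l+2}(\Omega)}
+\norm{(L_{\tg}-L_g)\p_t^2f_j}_{H^l(\Omega)}\Big).
\]
\end{theorem}

\begin{proof}
We identify the metrics with their pullbacks to $\Sigma$. Spanning the
space of $2$-jets is an open condition in the metric and the point. By
Lemma \ref{lem_jets} and compactness of $\G\times\overline\Omega$, there
are $f_1,\dots,f_J$ such that the $2$-jets of $v_j=L_gf_j$ span at every
point of $\overline\Omega$, for every $g\in\G$. Take a left inverse of the
matrix of these jets. Then, in local coordinates,
\begin{equation}\label{coefficients}
\text{each coefficient of a second order operator $\mathcal D$ equals }
\sum_{j=1}^Jc_j\,\mathcal Dv_j ,
\end{equation}
where the functions $c_j$ are bounded in $C^\infty$ and do not depend on
$\mathcal D$. For $\mathcal D=\Delta_g-\Delta_{\tg}$, (\ref{intertwine})
gives
\[
\mathcal Dv_j=(L_g-L_{\tg})\p_t^2f_j-\Delta_{\tg}(L_g-L_{\tg})f_j .
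\]
The leading coefficients of $\mathcal D$ are $g^{-1}-\tg^{-1}$, and
$\tg-g=\tg(g^{-1}-\tg^{-1})g$. The estimate follows.
\end{proof}

\section{Stability with boundary data}

Proposition \ref{prop_wedge} compares wave fields only up to a common
scalar factor. Such a factor does not affect the principal symbol.

\begin{lemma}\label{lem_gauge}
Let $O$ be $M$ or a column. Let $g,g'$ be uniformly positive metrics on
$O$ and let $v,v':O\to\R^{2J}$, all with uniform bounds in $C^\infty$.
Suppose that $v_{J+j}=\Delta_gv_j$ and $v'_{J+j}=\Delta_{g'}v'_j$ for
$j\le J$, that the $2$-jets of $v_1,\dots,v_J$ span uniformly, and that
$|v'|\ge c$. If $|v\wedge v'|\le C\theta$ with $\theta$ small, then, with
$\alpha=v\cdot v'/|v'|^2$,
\[
\norm{g'-g}_{C^l}+\norm{v-\alpha v'}_{C^l}+\norm{d\alpha}_{C^l}
\le C_l\,\theta^{1/2},\qquad l=0,1,\dots
\]
\end{lemma}

\begin{proof}
The function $e=v-\alpha v'$ is $O(\theta)$ in $C^0$. By interpolation it
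is $O(\theta^{1/2})$ in each $C^l$. Spanning implies $|v|\ge c$, so
$|\alpha|\ge c$. For $\mathcal D=\Delta_g-\alpha\Delta_{g'}\alpha^{-1}$ we
have
\[
\mathcal Dv_j=e_{J+j}-\alpha\Delta_{g'}(e_j/\alpha),\qquad j\le J .
\]
By (\ref{coefficients}), all coefficients of $\mathcal D$ are
$O(\theta^{1/2})$ in each $C^l$. The second order coefficients are
$g^{-1}-g'^{-1}$. The first order coefficients are those of
$\Delta_g-\Delta_{g'}$ plus $2\alpha^{-1}\nabla_{g'}\alpha$.
\end{proof}

We can now prove the estimate for partial data. It covers the internal
data as well as the metric.

\begin{theorem}\label{th_partial}
Let $\G$ be compact in $C^\infty$, let $\Sigma\subset\Gamma\times[0,T)$ be
semi-geodesic for all metrics in $\G$, and let $K\subset\Sigma$ be
compact. There is $\mu>0$ such that, whenever $g,\tg\in\G$ and
$\norm{\Lambda_{\tg}-\Lambda_g}\le\epsilon$ with $0<\epsilon\le1/2$,
\[
\norm{\Phi_{\tg}^*\tg-\Phi_g^*g}_{C^l(K)}\le C_l|\log\epsilon|^{-\mu},
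\qquad
\norm{(L_{\tg}-L_g)f}_{C^l(K)}\le C_{l,f}|\log\epsilon|^{-\mu}
\]
for all $l\ge0$ and all $f\in\F$.
\end{theorem}

\begin{proof}
We may assume that $K$ is a column, that $\epsilon$ is small, and that $f$
is real. Choose $f_1,\dots,f_J$ as in the proof of Theorem
\ref{th_finite}, so that the jets span on $K$, and include $f$ among them.
Put $f_{J+j}=\p_t^2f_j$. By (\ref{intertwine}) and Proposition
\ref{prop_wedge}, Lemma \ref{lem_gauge} applies to the pulled back metrics
and to $v=F_g\circ\Phi_g$, $v'=F_{\tg}\circ\Phi_{\tg}$. This gives the
first estimate, with $|\log\epsilon|^{-\mu}=\theta^{1/2}$. At $s=0$ we
have $v=v'$, and so $\alpha=1$. Integrating $\p_s\alpha$ gives
$\norm{\alpha-1}_{C^l}\le C_l\theta^{1/2}$, and the second estimate
follows.
\end{proof}

With full data the estimate extends across the cut locus. We embed the
manifold by its wave fields, in the spirit of the Poisson embedding of
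Lassas, Liimatainen and Salo \cite{LLS}.

\begin{theorem}\label{th_full}
Let $\Gamma=\p M$, let $\G$ be compact in $C^\infty$, and suppose that
$\max_{x\in M}d(x,\p M)<T$ for every metric in $\G$. There is $\mu>0$ such
that the following holds. If $g,\tg\in\G$ and
$\norm{\Lambda_{\tg}-\Lambda_g}\le\epsilon$ with $0<\epsilon\le1/2$, then
there is a diffeomorphism $\Psi$ of $M$, equal to the identity on $\p M$,
such that
\[
\norm{\Psi^*\tg-g}_{C^l(M)}\le C_l|\log\epsilon|^{-\mu},\qquad
l=0,1,\dots
\]
\end{theorem}

\begin{proof}
We may assume that $\epsilon$ is small. By Lemma \ref{lem_jets} and
compactness, choose $f_1,\dots,f_J$ so that the $2$-jets of the $W_gf_j$
span everywhere on $M$, for all $g\in\G$. Then the matrix valued map
\[
\Theta_g=F_g\otimes F_g/|F_g|^2
\]
is an immersion, and it separates points that are closer than a uniform
distance. By the second part of Lemma \ref{lem_jets} and compactness, it
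separates all points after finitely many sources are added. These
properties persist when the list is enlarged further, and we append
$f_{J+j}=\p_t^2f_j$. Thus the maps $\Theta_g$ are embeddings with uniform
smooth bounds, and $|\Theta_g(x)-\Theta_g(x')|\ge c\,d(x,x')$.

Write $s(x)=d(x,\p M)$ and $x=\gamma_y(s(x))$, where $y$ is a nearest
boundary point. We apply Proposition \ref{prop_wedge} in case (P) to the
column $\p M\times[0,2s_*]$, and in case (F) when $s(x)\ge s_*$. Let
$\theta$ be the larger of the two resulting parameters. For every $x$, the
point $\tilde x=\tilde\gamma_y(s(x))$ then satisfies
\begin{equation}\label{images}
|\Theta_g(x)-\Theta_{\tg}(\tilde x)|\le C\theta,\qquad
\tilde d(\tilde x,\p M)=s(x)+O(\theta).
\end{equation}
For $s(x)<2s_*$ we have $\tilde x=\Psi_0(x)$, where
$\Psi_0=\Phi_{\tg}\circ\Phi_g^{-1}$.

Let $\Pi$ be the nearest point projection onto $\Theta_{\tg}(M)$. It is
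smooth, with uniform bounds, in a neighbourhood of fixed size of the image
of $\{\tilde d(\cdot,\p M)\ge s_*/4\}$. Take a cutoff $0\le\chi(s)\le1$
equal to $1$ for $s\le s_*$ and supported in $s<2s_*$. Define
$\Psi=\Psi_0$ where $s<s_*$, and
\[
\Psi=\Theta_{\tg}^{-1}\circ\Pi\circ
\big(\chi\,\Theta_{\tg}\circ\Psi_0+(1-\chi)\Theta_g\big)
\quad\text{where }s>s_*/2 .
\]
By (\ref{images}) this is well defined, and the two formulas agree on the
overlap. The map $\Psi$ has uniform smooth bounds, fixes $\p M$, and maps
the interior to the interior. Moreover,
$|\Theta_{\tg}\circ\Psi-\Theta_g|\le C\theta$.

By interpolation, $\Theta_{\tg}\circ\Psi$ is within $C\theta^{1/2}$ of
$\Theta_g$ in $C^1$, so it is an embedding. Hence $\Psi$ is injective, and
its differential is uniformly invertible. Its image is open and closed, so
$\Psi$ is a diffeomorphism. Finally,
$|F_g\wedge(F_{\tg}\circ\Psi)|\le C\theta$. Lemma \ref{lem_gauge}, with
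$g'=\Psi^*\tg$, $v=F_g$ and $v'=F_{\tg}\circ\Psi$, completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BU} G. Bal and G. Uhlmann, Reconstruction of coefficients in
scalar second-order elliptic equations from knowledge of their solutions,
Comm. Pure Appl. Math. 66 (2013).

\bibitem{BZ} G. Bao and H. Zhang, Sensitivity analysis of an inverse
problem for the wave equation with caustics, J. Amer. Math. Soc. 27 (2014).

\bibitem{Be87} M. I. Belishev, An approach to multidimensional inverse
problems for the wave equation, Dokl. Akad. Nauk SSSR 297 (1987).

\bibitem{Be26} M. I. Belishev, On a stability of time-optimal version of
the Boundary Control method, arXiv:2604.02957 (2026).

\bibitem{BK} M. I. Belishev and Y. Kurylev, To the reconstruction of a
Riemannian manifold via its spectral data (BC-method), Comm. Partial
Differential Equations 17 (1992).

\bibitem{BKLS} K. Bingham, Y. Kurylev, M. Lassas and S. Siltanen,
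Iterative time-reversal control for inverse problems, Inverse Probl.
Imaging 2 (2008).

\bibitem{BKL16} R. Bosi, Y. Kurylev and M. Lassas, Stability of the unique
continuation for the wave operator via Tataru inequality and applications,
J. Differential Equations 260 (2016).

\bibitem{BKL22} R. Bosi, Y. Kurylev and M. Lassas, Reconstruction and
stability in Gelfand's inverse interior spectral problem, Anal. PDE 15
(2022).

\bibitem{BILL} D. Burago, S. Ivanov, M. Lassas and J. Lu, Quantitative
stability of Gel'fand's inverse boundary problem, Anal. PDE 18 (2025).

\bibitem{HKO} M. V. de Hoop, P. Kepley and L. Oksanen, Recovery of a
smooth metric via wave field and coordinate transformation reconstruction,
arXiv:1710.02749 (2017).

\bibitem{FO1} S. Filippas and L. Oksanen, On the blowup of quantitative
unique continuation estimates for waves and applications to stability
estimates, arXiv:2502.13040 (2025).

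\bibitem{FO2} S. Filippas and L. Oksanen, On the stability of an inverse
problem for waves via the Boundary Control method, J. Differential
Equations 453 (2026).

\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential
Operators I, Springer, 1990.

\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, Inverse Boundary
Spectral Problems, Chapman \& Hall/CRC, 2001.

\bibitem{LLT} I. Lasiecka, J.-L. Lions and R. Triggiani, Nonhomogeneous
boundary value problems for second order hyperbolic operators, J. Math.
Pures Appl. 65 (1986).

\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, The Poisson embedding
approach to the Calder\'on problem, Math. Ann. 377 (2020).

\bibitem{LL} C. Laurent and M. L\'eautaud, Quantitative unique
continuation for operators with partially analytic coefficients.
Application to approximate control for waves, J. Eur. Math. Soc. 21 (2019).

\bibitem{Le} G. Lebeau, Contr\^ole analytique I: estimations a priori,
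Duke Math. J. 68 (1992).

\bibitem{Ro91} L. Robbiano, Th\'eor\`eme d'unicit\'e adapt\'e au
contr\^ole des solutions des probl\`emes hyperboliques, Comm. Partial
Differential Equations 16 (1991).

\bibitem{Ro95} L. Robbiano, Fonction de co\^ut et contr\^ole des solutions
des \'equations hyperboliques, Asymptotic Anal. 10 (1995).

\bibitem{SU} P. Stefanov and G. Uhlmann, Stable determination of generic
simple metrics from the hyperbolic Dirichlet-to-Neumann map, Int. Math.
Res. Not. (2005).

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, On the stable recovery
of a metric from the hyperbolic DN map with incomplete data,
arXiv:1505.02853 (2015).

\bibitem{Ta} D. Tataru, Unique continuation for solutions to PDE's;
between H\"ormander's theorem and Holmgren's theorem, Comm. Partial
Differential Equations 20 (1995).

\end{thebibliography}
\end{document}
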